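# Restricted volumes detect the non-Kähler locus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Collins and Tosatti that the non-Kähler locus of a (1,1)-class on a compact Kähler manifold is the union of the subvarieties along which its restricted volume vanishes. We deduce the continuity of restricted volumes and of moving Seshadri constants. The proof also applies to smooth projective varieties in positive characteristic.

## 1. Introduction

We work in two settings at once.

* **(K)** $X$ is a connected compact Kähler manifold, and a *class* is an element of $H^{1,1}(X,\mathbf R)$.
* **(P)** $X$ is a smooth projective variety over an algebraically closed field of any characteristic. A *class* is an element of $N^1(X)_{\mathbf R}$, and "Kähler" means ample.

Let $n=\dim X\ge1$ and fix a Kähler class $\omega$. In (K), let $\mathrm{nK}(\alpha)$ be the non-Kähler locus of $\alpha$: the set of points at which every Kähler current in $\alpha$ has positive Lelong number. In (P), let $\mathrm{nK}(\alpha)$ be the augmented base locus $\mathbf B_+(\alpha)$. Subvarieties are irreducible.

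A *model* $Y\to X$ is a composite of blow-ups with smooth centres in (K), and of normalized blow-ups of nonzero ideals in (P). A *divisor* is a $\mathbf Q$-Cartier $\mathbf Q$-divisor on some model. We identify divisors and classes with their pull-backs.

A model is *adapted* to a subvariety $V$ if no centre contains the strict transform of $V$. A divisor *avoids* $V$ if it lives on an adapted model and its support does not contain that strict transform. A *$V$-decomposition* of $\alpha$ is an expression $\alpha=\beta+N$ with $\beta$ nef and $N$ an effective divisor avoiding $V$. For $d=\dim V>0$, put
$$
v_V(\alpha)=\sup\ \beta^d\cdot V,\qquad \langle\alpha^d\rangle_{X|V}=\lim_{\varepsilon\downarrow0}v_V(\alpha+\varepsilon\omega).
$$
The supremum is over all $V$-decompositions, and is $0$ if there are none. Intersection numbers are taken on the strict transform.

This is the numerical restricted volume of [CT22], with currents with analytic singularities replaced by their log resolutions. For a $\mathbf Q$-divisor $D$ on a complex projective manifold with $V\not\subset\mathbf B_+(D)$, it equals $\operatorname{vol}_{X|V}(D)$ [ELMNP, 2.11 and 2.13].

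**Theorem A.** *Let $\alpha$ be a class and $V$ an irreducible component of $\mathrm{nK}(\alpha)$. Then $d=\dim V>0$ and $\langle\alpha^d\rangle_{X|V}=0$. Consequently*
$$
\mathrm{nK}(\alpha)=\bigcup\,\{V:\ \dim V>0,\ \langle\alpha^{\dim V}\rangle_{X|V}=0\}.
$$

**Theorem B.** *The function $\alpha\mapsto\langle\alpha^d\rangle_{X|V}$ is continuous at every class $\alpha$ such that $V$ is not properly contained in a component of $\mathrm{nK}(\alpha)$.*

Let $E_x$ be the exceptional divisor of the blow-up of a point $x$. If $x\notin\mathrm{nK}(\alpha)$, the *moving Seshadri constant* $\epsilon(\alpha;x)$ is the supremum of the $t\ge0$ such that $\beta-tE_x$ is nef for some $\{x\}$-decomposition $\alpha=\beta+N$. If $x\in\mathrm{nK}(\alpha)$, it is $0$.

**Theorem C.** *The function $\alpha\mapsto\epsilon(\alpha;x)$ is continuous on the whole space of classes, and*
$$
\epsilon(\alpha;x)=\min_{V\ni x,\ \dim V>0}\left(\frac{\langle\alpha^{\dim V}\rangle_{X|V}}{\operatorname{mult}_xV}\right)^{1/\dim V}.
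$$

### Previous results

For $\mathbf R$-divisors on complex projective manifolds, Theorem A and the two continuity statements are the main results of Ein, Lazarsfeld, Mustață, Nakamaye and Popa [ELMNP, Theorems 5.2, 5.7, 6.2], building on Nakamaye [Nak03].

In setting (K), Theorem A is Conjecture 1.1 of Collins and Tosatti [CT22]. It was known in three cases:

* $\alpha$ is nef [CT15];
* $\alpha$ has a Zariski decomposition, which covers surfaces [CT22];
* $V$ is a divisor, by Witt Nyström [WN24] and Vu [Vu23].

The divisorial case also follows from Tosatti's recent proof of the transcendental Morse inequality [Tos26].

In positive characteristic, the nef case is due to Cascini, McKernan and Mustață [CMM14]. For a line bundle $L$, Boucksom, Cacciola and Lopez [BCL14] proved that $\operatorname{vol}_{X|V}(L)=0$ on each component $V$ of $\mathbf B_+(L)$. They point out that the vanishing of the limit, as in Theorem A, is much stronger. Murayama [Mur24] records the continuity of moving Seshadri constants as unknown in positive characteristic, even for smooth varieties.

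**What is new.** We prove the Collins–Tosatti conjecture for all classes and in every codimension. We also prove the corresponding statements in positive characteristic. We do not treat singular $X$.

### The method

Suppose that $V$ is a component of $\mathrm{nK}(\alpha)$ with positive restricted volume. As in [Nak03, ELMNP], every decomposition of $\alpha-s\omega$ has order at least $bs$ along $V$, for a constant $b>0$. We construct one of smaller order.

The difficulty is that the singularities of $\alpha+\varepsilon\omega$ need not stabilize on any model as $\varepsilon\to0$. We capture most of them on a fixed model, leaving a remainder $M$ that is small on $V$. We then truncate $M$ at the scale $s$. A volume estimate shows that the truncation can be doubled while creating very little vanishing along $V$. The doubling is what allows the result to be glued to a global decomposition. The proof uses none of the known cases of Theorem A.

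## 2. Conventions and quoted results

For a nonzero coherent ideal $\mathfrak a$, let $\operatorname{div}\mathfrak a$ be the effective divisor it defines on a model where it is invertible. For $V\ne X$, let $\operatorname{ord}_V$ be the divisorial valuation given by the order of vanishing at a general point of $V$.

Given divisors $D_1,D_2$, there is a model on which $D=\min(D_1,D_2)$ is a divisor and **$D_1-D$ and $D_2-D$ have disjoint supports**. To see this, add a common divisor to make both effective, and principalize $\mathcal O(-mD_1)+\mathcal O(-mD_2)$ for divisible $m$. We always take minima on such a model. In particular, every divisor is a difference $D_+-D_-$ of effective divisors with disjoint supports.

We often use the following elementary fact.

**Monotonicity.** Let $\beta,\beta'$ be nef, and suppose that $\beta'-\beta$ is the sum of a nef class and an effective divisor not containing a subvariety $Z$. Then replacing $\beta$ by $\beta'$ in an intersection product of nef classes on $Z$ does not decrease it.

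We use Hironaka's theorems in (K), the negativity lemma, and the following results.

**(F1)** If $\alpha$ is not big, then $\mathrm{nK}(\alpha)=X$. If $\alpha$ is big, there are a nonzero ideal $\mathfrak a$ with zero set $\mathrm{nK}(\alpha)$, a rational $a>0$, and $\varepsilon>0$ such that $\alpha-\varepsilon\omega-a\operatorname{div}\mathfrak a$ is nef. Conversely, if $\alpha-\varepsilon\omega$ has a $V$-decomposition for some $\varepsilon>0$, then $V\not\subset\mathrm{nK}(\alpha)$. See [Bou04, Theorem 3.17], [Dem92] and [ELMNP, §1].

**(F2)** A class $\xi$ is nef if and only if $\xi\cdot\eta^{\dim Z-1}\cdot Z\ge0$ for all positive-dimensional subvarieties $Z$ and all Kähler classes $\eta$. In (K) this is [DP04, Corollary 0.4].

**(F3)** If $\beta,\gamma$ are nef on a $d$-dimensional compact Kähler manifold or projective variety, and $\beta^d>d\,\beta^{d-1}\cdot\gamma$, then $\beta-\gamma$ is big. See [Pop16] and [Laz04, 2.2.15].

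**(F4)** The volume is continuous, invariant under pull-back to models, and positive exactly on big classes. For big $\xi$, it is the supremum of $\beta^n$ over all $\xi=\beta+N$ with $\beta$ nef and $N\ge0$. In (K) it is also the supremum of $\int T_{\rm ac}^n$ over closed positive currents $T\in\xi$. See [Bou02, Laz04, Tak07].

## 3. Three lemmas

The first lemma is a form of Păun's gluing principle [Pău98]. Say that a class is *nef on* a Zariski closed set $S$ if the inequalities in (F2) hold for all $Z\subset S$.

**Lemma 1.**

*(a) If $P$ is nef, $R\ge0$, and $P+R$ is nef on $\operatorname{Supp}R$, then $P+R$ is nef.*

*(b) If $\xi-D_1$ and $\xi-D_2$ are nef, then so is $\xi-\min(D_1,D_2)$.*

*Proof.* (a) If $Z\not\subset\operatorname{Supp}R$, then $R\cdot Z$ is effective, so the inequality in (F2) holds for $Z$. For the remaining $Z$ it holds by assumption.

(b) Put $D=\min(D_1,D_2)$, and apply (a) with $P=\xi-D_1$ and $R=D_1-D$. On $\operatorname{Supp}R$, the class $\xi-D$ agrees with $\xi-D_2$. ∎

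Part (b) of the next lemma is the analogue of [ELMNP, Lemma 5.12].

**Lemma 2.** *Let $\alpha$ be big.*

*(a) For every $\varepsilon>0$ there is a divisor $G=g\operatorname{div}\mathfrak g$, with $\mathfrak g$ an ideal on $X$ and $g>0$, with two properties: $\alpha+\varepsilon\omega-G$ is nef, and $G\le N$ whenever $N\ge0$ and $\alpha-N$ is nef.*

*(b) There is $b=b(X,\omega)>0$ with the following property. If $V\subset\mathrm{nK}(\alpha)$, $0<s\le1$, $N\ge0$, and $\alpha-s\omega-N$ is nef, then $\operatorname{ord}_VN\ge bs$.*

*Proof in (K).* (a) Let $T_{\min}$ be a positive current with minimal singularities in $\alpha$. Demailly's approximation theorem [Dem92] gives a current $T\ge-\varepsilon\omega$ in $\alpha$ that is less singular than $T_{\min}$ and has analytic singularities of type $\mathfrak g^g$, with $g$ rational. Put $G=g\operatorname{div}\mathfrak g$. The class $\alpha+\varepsilon\omega-G$ contains a positive current with bounded potentials, so it is nef.

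Suppose $\alpha-N$ is nef. On a sufficiently high model, choose $F\ge0$ with $\alpha-F$ Kähler. For $0<t<1$, the class $\alpha$ then contains the sum of a Kähler form and $[(1-t)N+tF]$. This sum is the pull-back of a positive current on $X$, so $G\le(1-t)N+tF$. Let $t\to0$.

(b) On a model carrying $N$, choose $F\ge0$ such that $\frac s2\omega-tF$ is Kähler for all small $t>0$. Then $\alpha-\frac s2\omega-N-tF$ is Kähler. Pushing forward gives a current $T\ge\frac s2\omega$ in $\alpha$ whose generic Lelong number along $V$ is $\operatorname{ord}_V(N+tF)$.

By [Dem92, Theorem 1.1], there is $C=C(X,\omega)>0$ such that, for all $h,\eta>0$, the class $\alpha$ contains a current that is smooth off $\{\nu(T,\cdot)\ge h\}$ and is at least $(\frac s2-Ch-\eta)\omega$. For $h=s/(4C)$ and small $\eta$, this is a Kähler current. Hence $\nu(T,\cdot)\ge s/(4C)$ on $V$. Let $t\to0$.

*Proof in (P).* Let $\xi$ be big and $k\ge1$ an integer. Choose a $\mathbf Q$-divisor $L$ such that $L-\xi$ and $\xi+\omega/k-L$ are ample. Let $J_k$ be the asymptotic multiplier ideal $\mathcal J(k\|L\|)$ in characteristic $0$, and the asymptotic test ideal $\tau(k\|L\|)$ in positive characteristic. We use two properties of these ideals ([Laz04, Chapter 11], [Mus13]).

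* If $H$ is very ample and $L'$ is integral with $L'-kL$ ample, then $J_k(K_X+L'+(n+1)H)$ is globally generated.
* For divisible $l$, the base ideal of $|klL|$ is contained in $J_k^{\,l}$, by subadditivity.

We may choose $L'-kL$ of bounded norm. The first property then gives $C=C(X,\omega)>0$ such that
$$\xi+\tfrac Ck\omega-\tfrac1k\operatorname{div}J_k\quad\text{is nef.}$$

If $N\ge0$ and $\xi-N$ is nef, then $L-N$ is big and nef. So $L-N-tF$ is ample for a fixed $F\ge0$ and all small $t>0$. The second property gives $\operatorname{div}J_k\le k(N+tF)$, and hence $\operatorname{div}J_k\le kN$. Taking $\xi=\alpha$ and $k$ large proves (a).

For (b), take $\xi=\alpha-\frac s2\omega$ and $k=\lfloor2C/s\rfloor+1$. Since $C/k<s/2$, (F1) forces $J_k$ to vanish on $V$. Therefore $\operatorname{ord}_VN\ge1/k\ge s/(2C+1)$. ∎

The Kähler proof of the third lemma adapts an envelope argument of Darvas, Di Nezza and Lu [DDL21].

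**Lemma 3.** *Let $D\ge0$ be a divisor on a model $Y$, and suppose that $A$ and $A-D$ are nef. For every integer $\lambda\ge1$,*
$$
\operatorname{vol}(A-\lambda D)\ \ge\ A^n-\lambda^n\big(A^n-(A-D)^n\big).
$$

*Proof in (K).* By continuity, we may assume that $A$ and $A-D$ contain Kähler forms $\chi$ and $\chi'$. Write $\chi+dd^cu=\chi'+[D]$.

Let $u_j$ be the regularized maximum of $u$ and $-j$. These functions are smooth and $\chi$-psh, and they decrease to $u$. Near any compact set $K\subset Y\setminus\operatorname{Supp}D$, they equal $u$ for large $j$.

Let $w_j$ be the largest $\chi$-psh function below $\lambda u_j$. It is $C^{1,1}$ [Tos18], and its Monge–Ampère measure is carried by the contact set $C_j=\{w_j=\lambda u_j\}$. Almost everywhere on $C_j$,
$$
0\le\chi+dd^cw_j=\chi+\lambda\,dd^cu_j\le\lambda(\chi+dd^cu_j).
$$
Put $\rho=\chi+\lambda\,dd^cu$ on $Y\setminus\operatorname{Supp}D$. Splitting $C_j$ into its parts inside and outside $K$ gives, for large $j$,
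$$
A^n\le\int_{C_j\cap K}\rho^n+\lambda^n\Big(A^n-\int_K\chi'^n\Big).
$$
For large $j$ the compact sets $C_j\cap K$ decrease. Their intersection $C$ satisfies
$$
\int_C\rho^n\ \ge\ m_K:=A^n-\lambda^n\Big(A^n-\int_K\chi'^n\Big).
$$

Suppose $m_K>0$. Then $C\neq\emptyset$, so $w=\lim w_j$ is not identically $-\infty$ and is $\chi$-psh. The inequality $\chi+dd^cw_j\ge\mathbf 1_C\,\rho\ge0$ passes to the weak limit.

Since $w\le\lambda u$, the current $T=\chi+dd^cw-\lambda[D]$ is positive. It lies in $A-\lambda D$ and satisfies $T_{\rm ac}\ge\mathbf 1_C\,\rho$. By (F4), $\operatorname{vol}(A-\lambda D)\ge m_K$. This inequality is trivial if $m_K\le0$. Now let $K$ exhaust $Y\setminus\operatorname{Supp}D$.

*Proof in (P).* By continuity and homogeneity, we may assume that $A$ is very ample, $D$ is Cartier, and $A-D$ is ample. Then
$$
h^0(kA)-h^0(kA-\lambda kD)\le\sum_{j=0}^{\lambda k-1}h^0(D,kA-jD)\le\sum_{j=0}^{\lambda k-1}h^0(D,\lambda kA-jD).
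$$
We have $\lambda kA-jD=j(A-D)+(\lambda k-j)A$. So for large $k$, Fujita's vanishing theorem shows that every term in the last sum is an Euler characteristic. After multiplication by $n!/k^n$, that sum tends to
$$
n\int_0^\lambda(\lambda A-tD)^{n-1}\cdot D\,dt=\lambda^n\big(A^n-(A-D)^n\big).\qquad∎
$$

## 4. The key estimate

Let $V\subset X$ have dimension $d\ge1$ and codimension $c\ge1$. Let $X'$ be an adapted model and $V'$ the strict transform of $V$, which we assume smooth in (K). Put $E=\operatorname{div}\mathcal I_{V'}$. Let $\kappa$ be a Kähler class on $X'$, and put $v=\kappa^d\cdot V'$.

**Proposition 4.** *For every rational $\sigma\in(0,1)$ there is $\tau_0>0$ with the following property. Let $M\ge0$ be a divisor avoiding $V$ such that $\kappa-M$ is nef and*
$$
4^n\big(v-(\kappa-M)^d\cdot V\big)\le\tfrac12\sigma^cv.\tag{1}
$$
*Then for every rational $\tau\in(0,\tau_0)$ there is a divisor $U$ such that*
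$$
U\ge4\min(M,\tau E),\qquad\kappa-U\ \text{is nef},\qquad\operatorname{ord}_VU<\sigma\tau.
$$

It is essential that $\tau_0$ does not depend on $M$. The same holds for all implied constants in the proof.

*Proof.* We work on a model carrying all the divisors involved. Let $\widetilde E$ be the prime divisor defining $\operatorname{ord}_V$. It is the only component of $E$ dominating $V'$, and it has coefficient $1$ in $E$.

Fix $q>0$ such that $A=q\kappa-E$ is nef. A general fibre of $\widetilde E\to V'$ maps birationally onto $\mathbf P^{c-1}$, and $A$ restricts to the hyperplane class on it. Hence
$$
\xi_1\cdots\xi_d\cdot A^{c-1}\cdot\widetilde E=\xi_1\cdots\xi_d\cdot V\tag{2}
$$
for classes $\xi_i$ from any adapted model. Since $\kappa^{d+1}$ vanishes on $E$, expanding gives
$$
\kappa^n-(\kappa-tE)^n=\binom nc\,v\,t^c+O(t^{c+1}).\tag{3}
$$

Put $v_M=(\kappa-M)^d\cdot V$, so that $0\le v_M\le v$. For $0<t<1/q$, define
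$$
S(M,t)=t\sum_{j=0}^{n-1}(\kappa-M)^j\cdot(\kappa-tE)^{n-1-j}\cdot\widetilde E.
$$
Substitute $\kappa-tE=(1-qt)\kappa+tA$ and expand. All terms are nonnegative, and we keep those with exactly $c-1$ factors $A$. By (2) and monotonicity,
$$
S(M,t)\ \ge\ t^c(1-qt)^d\,v_M\sum_{j=0}^d\binom{n-1-j}{c-1}=\binom nc\,v_M\,t^c(1-qt)^d.\tag{4}
$$
This also holds with $M$ replaced by $0$.

*The truncation costs little volume.* Put $M'=\min(M,\tau E)$. For $\tau<1/q$, the class $\kappa-M'$ is nef by Lemma 1(b). The effective divisor $\tau E-M'$ contains $\widetilde E$ with coefficient $\tau$. So $M-M'$ is disjoint from $\widetilde E$, and
$$
(\kappa-M')^n-(\kappa-\tau E)^n=(\tau E-M')\cdot\sum_{j=0}^{n-1}(\kappa-M')^j(\kappa-\tau E)^{n-1-j}\ \ge\ S(M,\tau).
$$
Together with (3) and (4), this gives
$$
\kappa^n-(\kappa-M')^n\le\binom nc(v-v_M)\,\tau^c+O(\tau^{c+1}).
$$

*Construction of $U$.* Lemma 3 with $\lambda=4$ and hypothesis (1) give
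$$
\operatorname{vol}(\kappa-4M')\ge\kappa^n-\tfrac12\binom nc\,v\,(\sigma\tau)^c-O(\tau^{c+1}).
$$
The right side is positive for small $\tau$. By (F4), there is $U\ge4M'$ such that $\kappa-U$ is nef and
$$
\kappa^n-(\kappa-U)^n\le\tfrac12\binom nc\,v\,(\sigma\tau)^c+O(\tau^{c+1}).\tag{5}
$$

*The order of $U$.* Suppose that $\operatorname{ord}_VU\ge t:=\sigma\tau$, and put $U'=\min(U,tE)$. Then $\kappa-U'$ is nef by Lemma 1(b). The divisor $U'$ contains $\widetilde E$ with coefficient exactly $t$, so $tE-U'$ is effective and does not contain $\widetilde E$. By monotonicity,
$$
\kappa^n-(\kappa-U)^n\ \ge\ \kappa^n-(\kappa-U')^n=U'\cdot\sum_{j=0}^{n-1}\kappa^j(\kappa-U')^{n-1-j}\ \ge\ S(0,t).
$$
By (4), the right side is at least $\binom nc v(\sigma\tau)^c-O(\tau^{c+1})$. This contradicts (5) when $\tau$ is smaller than a constant independent of $M$. ∎

## 5. Proof of Theorem A

If $V\not\subset\mathrm{nK}(\alpha)$, then (F1) gives $v_V(\alpha)\ge\varepsilon^d\,\omega^d\cdot V>0$ for some $\varepsilon>0$. So it suffices to prove the assertion about components. If $\alpha$ is not big, the only component is $X$, and the assertion is the continuity of the volume. We therefore assume that $\alpha$ is big.

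After rescaling $\omega$, (F1) gives a divisor $B=a\operatorname{div}\mathfrak a$ such that $\mathfrak a$ has zero set $\mathrm{nK}(\alpha)$ and
$$\alpha-\omega-B\quad\text{is nef.}$$

Suppose that $x$ is an isolated point of $\mathrm{nK}(\alpha)$, and let $B_x$ be the part of $B$ lying over $x$. The class $\alpha-\omega-(B-B_x)$ is trivial on $\operatorname{Supp}B_x$, so it is nef by Lemma 1(a). This contradicts (F1). Thus every component has positive dimension.

Let $V$ be a component of dimension $d$ and codimension $c$, and let $W$ be the union of the other components. Suppose, for a contradiction, that
$$\delta:=\langle\alpha^d\rangle_{X|V}>0.$$

Choose $m\ge1$ with $(\mathcal I_V\mathcal I_W)^m\subset\mathfrak a$, and put $r=am$. With $b$ as in Lemma 2(b), fix a rational $\sigma\in(0,1)$ such that
$$\sigma r\le b.\tag{6}$$
For rational $\varepsilon>0$, choose $V$-decompositions
$$
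\alpha+\varepsilon\omega=\beta_\varepsilon+N_\varepsilon\qquad\text{with}\qquad\beta_\varepsilon^d\cdot V\to\delta\quad(\varepsilon\to0).
$$

### Step 1. A fixed divisor below all the $N_\varepsilon$

We claim that for every $\varepsilon_0>0$ there is a $V$-decomposition
$$
\alpha+\varepsilon_0\omega=\beta+G\qquad\text{with }G\le N_\varepsilon\text{ for all small }\varepsilon.\tag{7}
$$

Let $G_0=g\operatorname{div}\mathfrak g$ be given by Lemma 2(a) for $\varepsilon_0/2$. Put $G=(1-\eta)G_0$ with $\eta>0$ rational. For small $\eta$, the class
$$
\beta:=\alpha+\varepsilon_0\omega-G=(1-\eta)\big(\alpha+\tfrac{\varepsilon_0}2\omega-G_0\big)+\big(\eta\alpha+(1+\eta)\tfrac{\varepsilon_0}2\omega\big)
$$
is nef. Fix such an $\eta$.

The class $\alpha-(N_\varepsilon+\varepsilon B)/(1+\varepsilon)$ is nef, so $G_0\le N_\varepsilon+\varepsilon B$. Fix a model $Y_0$ carrying $G_0$. There $G_0$ has finitely many components, so for small $\varepsilon$ the push-forward of $N_\varepsilon-G$ to $Y_0$ is effective. Since $G-N_\varepsilon$ is nef over $Y_0$, the negativity lemma gives $G\le N_\varepsilon$.

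In particular $\operatorname{ord}_VG=0$. So $\mathfrak g$ does not vanish identically on $V$, and $G$ avoids $V$. This proves (7).

We have $\beta-\beta_\varepsilon=(\varepsilon_0-\varepsilon)\omega+(N_\varepsilon-G)$. Monotonicity gives
$$
\delta\le\beta^d\cdot V\le v_V(\alpha+\varepsilon_0\omega),
$$
so $\beta^d\cdot V\to\delta$ as $\varepsilon_0\to0$. Choose $C$ with $C\omega-\alpha-\omega$ nef. For $\varepsilon_0\le1$, monotonicity also gives $\beta^{d-1}\cdot\omega\cdot V\le C^{d-1}\omega^d\cdot V$.

Using (F3), we may now **fix** $\varepsilon_0$, $\beta$ and $G$ such that
$$
4^n(\beta^d\cdot V-\delta)<\tfrac12\sigma^c\delta\tag{8}
$$
and such that $\gamma:=\frac12\beta-\varepsilon_0\omega$ is big on the strict transform of $V$.

### Step 2. A fixed model

This step follows the strategy of [CT15]. We construct an adapted model $X'$ carrying $G$, and effective divisors $F,H$ on $X'$ avoiding $V$, with the following properties. Here $V'$ is the strict transform, smooth in (K), and $E=\operatorname{div}\mathcal I_{V'}$.

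1. The class $(\gamma-F)|_{V'}$ is Kähler.
2. We have $B\le rE+H$.
3. We have $\theta H\le F$ for all small $\theta>0$.

Start with an adapted model carrying $G$ and $\operatorname{div}\mathcal I_W$.

In (K), first make $V'$ smooth. After further blow-ups with smooth centres properly contained in $V'$, we can write $\gamma|_{V'}$ as a Kähler class plus $\sum a_iC_i$, with $a_i\in\mathbf Q_{\ge0}$ and $C_i\subset V'$ smooth divisors. Blow up the $C_i$ successively in the ambient manifold. This leaves $V'$ unchanged, and the pull-back of the $i$-th exceptional divisor restricts to $C_i$. The corresponding combination $F$ satisfies property 1.

In (P), Kodaira's lemma writes $\gamma|_{V'}$ as an ample class plus $a_1C_1$, with $C_1$ an effective Cartier divisor on $V'$ and $a_1\in\mathbf Q_{\ge0}$. Take the normalized blow-up of the ambient variety along the subscheme $C_1$, and let $F$ be $a_1$ times the exceptional divisor. The new $V'$ is finite over the old one, so property 1 holds.

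In both settings, there is an effective Cartier divisor $H_0$ on $X'$, avoiding $V$, whose complement maps isomorphically onto an open subset of $X\setminus W$. On this complement, $\mathcal I_{V'}^m\subset\mathfrak a\,\mathcal O_{X'}$. By the Nullstellensatz, $\mathcal I_{V'}^m(-lH_0)\subset\mathfrak a\,\mathcal O_{X'}$ for some $l$. So property 2 holds with $H=alH_0$. Adding a small positive multiple of $H$ to $F$ preserves property 1 and gives property 3.

Finally, let $\kappa=\beta+\omega'$, where $\omega'$ is a small Kähler class on $X'$, and put $v=\kappa^d\cdot V'\ge\delta$. Note that $\gamma=\alpha-G-\frac12\beta$. By (8) and property 1, we may **fix** $\omega'$ so small that
$$
4^n(v-\delta)<\tfrac12\sigma^cv,\qquad\big(\alpha-G-F-\tfrac12\kappa\big)\big|_{V'}\ \text{is Kähler}.\tag{9}
$$
Let $\tau_0$ be the constant of Proposition 4 for $X'$, $\kappa$ and $\sigma$.

### Step 3. A decomposition of $\alpha-s\omega$

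Choose a rational $\theta\in(0,1)$ so small that $\tau:=r\theta<\tau_0$, that $\theta H\le F$, and that
$$
\Gamma_s:=\alpha-s\omega-(1-\theta)G-F-\tfrac12\kappa
$$
is Kähler on $V'$ for all $s\in[0,\theta]$. This is possible by (9).

Next take a small rational $\varepsilon\le\min(\theta/2,\varepsilon_0)$, and put
$$
M=(1-\theta)(N_\varepsilon-G).
$$
By (7), $M$ is effective and avoids $V$. The class
$$
\kappa-M=(1-\theta)\big(\beta_\varepsilon+(\varepsilon_0-\varepsilon)\omega\big)+\theta\beta+\omega'
$$
is nef. It exceeds $\beta_\varepsilon$ by $(\varepsilon_0-\varepsilon)\omega+\omega'+\theta(N_\varepsilon-G)$, so $(\kappa-M)^d\cdot V\ge\beta_\varepsilon^d\cdot V$. By (9), hypothesis (1) holds once $\varepsilon$ is small enough. Fix such an $\varepsilon$.

Put $M'=\min(M,\tau E)$, and let $U$ be **half** the divisor given by Proposition 4. Thus
$$
U\ge2M',\qquad\tfrac12\kappa-U\ \text{is nef},\qquad\operatorname{ord}_VU<\tfrac12\sigma\tau.\tag{10}
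$$

Set $s=\theta-(1-\theta)\varepsilon$, which lies in $[\theta/2,\theta]$, and
$$
N=(1-\theta)N_\varepsilon+\theta B=(1-\theta)G+M+\theta B.
$$
Then the class
$$
P:=\alpha-s\omega-N=(1-\theta)\beta_\varepsilon+\theta(\alpha-\omega-B)
$$
is nef.

### Step 4. Lowering the order along $V$

Write
$$
M'+\theta B-F-U=R-R',
$$
where $R$ and $R'$ are effective with disjoint supports. Since $F+U\ge0$, we have $R\le M'+\theta B\le N$.

We have $\theta B\le\tau E+\theta H\le\tau E+F$ and $U\ge2M'$. Hence $R-R'\le\tau E-M'$. The right side is effective, so
$$R\le\tau E-M'.$$
It follows that $\operatorname{Supp}R$ lies over $V'$ and is disjoint from $\operatorname{Supp}(M-M')$. This is where the factor $2$ in (10) is used.

By the definitions,
$$
P+R=\Gamma_s+\big(\tfrac12\kappa-U\big)-(M-M')+R'.
$$
The last two terms are disjoint from $\operatorname{Supp}R$. The class $\frac12\kappa-U$ is nef. The class $\Gamma_s$ is pulled back from $X'$ and is Kähler on $V'$, so it is nef on $\operatorname{Supp}R$. By Lemma 1(a), the class
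$$
P+R=\alpha-s\omega-(N-R)
$$
is nef. Since $N-R\ge0$, Lemma 2(b) gives $\operatorname{ord}_V(N-R)\ge bs$.

On the other hand, $G$, $M$, $M'$ and $F$ all have order $0$ along $V$. So (10) and (6) give
$$
\operatorname{ord}_V(N-R)=\min\big(\theta\operatorname{ord}_VB,\ \operatorname{ord}_VU\big)<\tfrac12\sigma r\theta\le\tfrac12b\theta\le bs.
$$
This contradiction shows that $\delta=0$. ∎

## 6. Proofs of Theorems B and C

**Proof of Theorem B.** Suppose first that $V\not\subset\mathrm{nK}(\alpha)$. By (F1), every class near $\alpha$ has a $V$-decomposition. Fix a rational $t\in(0,1)$. For $\alpha'$ near $\alpha$, both $(1+t)\alpha-\alpha'$ and $\alpha'-(1-t)\alpha$ have $V$-decompositions. Adding decompositions gives
$$
(1-t)^dv_V(\alpha)\le v_V(\alpha')\le(1+t)^dv_V(\alpha).
$$
So on the open set of classes with $V\not\subset\mathrm{nK}(\alpha)$, the function $v_V$ is continuous and equals the restricted volume.

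Suppose now that $V$ is a component of $\mathrm{nK}(\alpha)$. For each $\varepsilon>0$, all $\alpha'$ near $\alpha$ satisfy $\langle\alpha'^d\rangle_{X|V}\le v_V(\alpha+\varepsilon\omega)$. By Theorem A, the right side tends to $0$ with $\varepsilon$. ∎

**Proof of Theorem C.** The case $n=1$ is trivial, so assume $n\ge2$. Let $\widetilde X$ be the blow-up of $x$. For $V\ni x$ of dimension $d>0$, let $\widetilde V$ be its strict transform. If $\beta$ is a class on a model adapted to $x$, then
$$
(\beta-tE_x)^d\cdot\widetilde V=\beta^d\cdot V-t^d\operatorname{mult}_xV.\tag{11}
$$
Every $\{x\}$-decomposition is a $V$-decomposition. Therefore
$$
\epsilon(\alpha;x)^d\operatorname{mult}_xV\le\langle\alpha^d\rangle_{X|V}.\tag{12}
$$

If $x\in\mathrm{nK}(\alpha)$, take for $V$ a component through $x$. Theorem A gives the formula, and (12) with Theorem B gives continuity at $\alpha$.

Now let $x\notin\mathrm{nK}(\alpha)$. Continuity at $\alpha$ follows by adding decompositions, exactly as in Theorem B. It remains to find $V$ with equality in (12). Put $t_0=\epsilon(\alpha;x)>0$ and $\xi=\alpha-t_0E_x$.

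We claim that $\mathrm{nK}(\xi)$ meets $E_x$. Otherwise, (F1) gives an effective divisor $N$ avoiding $x$ and a rational $t_1>t_0$ such that $\alpha-N-t_1E_x$ is nef. The class $\alpha-N$ is trivial on $E_x$, so it is nef by Lemma 1(a). This contradicts the definition of $t_0$.

Let $Z$ be a component of $\mathrm{nK}(\xi)$ meeting $E_x$. By Theorem A, $p=\dim Z>0$ and $\langle\xi^p\rangle_{\widetilde X|Z}=0$.

For $\varepsilon>0$, take $G$ from Lemma 2(a), and put $\gamma_\varepsilon=\alpha+\varepsilon\omega-G$. For $t<t_0$, choose an $\{x\}$-decomposition $\alpha=\beta+N$ with $\beta-tE_x$ nef. Since $G\le N$, the divisor $G$ avoids $x$. We have
$$
\gamma_\varepsilon-tE_x=(\beta-tE_x+\varepsilon\omega)+(N-G).
$$
On $\operatorname{Supp}(N-G)$, this class agrees with the nef class $\gamma_\varepsilon$. So it is nef by Lemma 1(a), and letting $t\to t_0$ shows that $\gamma_\varepsilon-t_0E_x$ is nef.

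Thus $\xi+\varepsilon\omega=(\gamma_\varepsilon-t_0E_x)+G$ is a $Z$-decomposition. It follows that
$$
(\gamma_\varepsilon-t_0E_x)^p\cdot Z\to0\qquad(\varepsilon\to0).
$$
If $Z\subset E_x$, this number would equal $t_0^p\deg Z>0$ for every $\varepsilon$. So $Z=\widetilde V$ for some $V\ni x$.

The divisor $G$ lies below the effective part of every $V$-decomposition of $\alpha$. Monotonicity therefore gives $\gamma_\varepsilon^p\cdot V\ge v_V(\alpha)=\langle\alpha^p\rangle_{X|V}$. By (11), $\langle\alpha^p\rangle_{X|V}\le t_0^p\operatorname{mult}_xV$, which is equality in (12). ∎
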